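\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Non-rigidity Theorem}
\newtheorem*{thmB}{Multiplier Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title[Non-rigidity in the Semi-Siegel H\'enon Family]{Non-rigidity in the Semi-Siegel H\'enon Family: The Full Dissipative Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yang proved that two golden-mean semi-Siegel H\'enon maps with sufficiently small Jacobians of different moduli are not $C^1$ conjugate on their Siegel boundaries. We remove the smallness assumption and allow every rotation number in Herman's class, hence every Diophantine one. In this whole range, the modulus of the Jacobian is a bi-Lipschitz invariant of the boundary dynamics, and $C^1$ conjugacy classes are countable. When the boundary is a Jordan curve, its $C^1$ class determines the Jacobian up to a power of the neutral multiplier, and the $C^1$ class of the closed Siegel disk determines the map. The proofs replace renormalization by a two-dimensional version of a theorem of Ghys and Herman.
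\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

For a quadratic polynomial $f_c(z)=z^2+c$, the fine geometry of a Siegel disk of bounded type is dictated by its rotation number. This paper concerns the failure of that principle one dimension higher, for the \emph{complex quadratic H\'enon maps}
\[
H_{c,b}(x,y)=(x^2+c-by,\,x), \qquad b\neq0 .
\]
These are automorphisms of $\C^2$ with constant Jacobian $b$. Let $H_{\mu,\nu}$ denote the one that has a fixed point $\mathbf p$ with multipliers $\mu$ and $\nu$, so that $b=\mu\nu$. Throughout,
\[
\mu=e^{2\pi i\theta}, \qquad \theta\in\R\setminus\mathbb Q, \qquad 0<|\nu|<1 .
\]

\emph{Herman's class} $\cH$ consists of those $\theta$ for which every analytic circle diffeomorphism with rotation number $\theta$ is analytically conjugate to a rotation. It contains all Diophantine numbers, and its elements satisfy the Brjuno condition \cite{Yo}. For $\theta\in\cH$ the map $H_{\mu,\nu}$ is therefore linearizable at $\mathbf p$, or \emph{semi-Siegel}. The linearization extends to a biholomorphism
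\[
\Phi:\D\times\C\to\mathcal C, \qquad H_{\mu,\nu}\circ\Phi(z,w)=\Phi(\mu z,\nu w),
\]
onto the component $\mathcal C\ni\mathbf p$ of the interior of the set of points with bounded forward orbit (see \cite{BS,MNTU}). Put $\phi(z):=\Phi(z,0)$. The \emph{Siegel disk} is $\cD:=\phi(\D)$, and the \emph{Siegel boundary} is $\partial\cD:=\overline{\cD}\setminus\cD$.

Two such maps $H_1,H_2$ are \emph{bi-Lipschitz conjugate} on their Siegel boundaries if $h\circ H_1=H_2\circ h$ for a bi-Lipschitz homeomorphism $h:\partial\cD_1\to\partial\cD_2$. They are \emph{$C^1$ conjugate} there if, moreover, $h$ and $h^{-1}$ extend to $C^1$ maps of $\C^2=\R^4$.

Earlier results on $\partial\cD$ rest on the renormalization theory of Gaidashev and Yampolsky \cite{GaYa}, which requires the golden-mean multiplier $\mu_*=e^{\pi i(\sqrt5-1)}$ and a small Jacobian.

\begin{thm}[Gaidashev, Radu, Yampolsky \cite{GaRYa}]\label{GRY}
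For some $\epsilon>0$, the Siegel boundary of $H_{\mu_*,\nu}$ is a Jordan curve whenever $|\nu|<\epsilon$.
\end{thm}

\begin{thm}[Yang \cite{Y1}]\label{Yang}
If $|\nu_1|<|\nu_2|<\epsilon$, then $H_{\mu_*,\nu_1}$ and $H_{\mu_*,\nu_2}$ are not $C^1$ conjugate on their Siegel boundaries.
\end{thm}

In the same range, the boundary is not $C^1$-smooth \cite{YaY}, and it has unbounded geometry for a dense $G_\delta$ set of parameters \cite{Y2}. The model for Theorem \ref{Yang} is the non-rigidity of the period-doubling Cantor set, discovered by de Carvalho, Lyubich and Martens \cite{dCLM}.

Our main result covers all dissipative Jacobians and almost every rotation number. It assumes nothing about the topology of the boundary.

\begin{thmA}
Let $\theta\in\cH$ and $0<|\nu_1|,|\nu_2|<1$, and write $H_j=H_{\mu,\nu_j}$.
\begin{enumerate}[label=(\roman*)]
\item If $|\nu_1|\neq|\nu_2|$, then $H_1$ and $H_2$ are not bi-Lipschitz conjugate on their Siegel boundaries.
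\item Given $\nu_1$, there are at most countably many $\nu_2$ for which $H_1$ and $H_2$ are $C^1$ conjugate on their Siegel boundaries.
\end{enumerate}
\end{thmA}

For Jordan boundaries we can locate this countable set.

\begin{thmB}
In the same setting, suppose that $\partial\cD_1$ is a Jordan curve.
\begin{enumerate}[label=(\roman*)]
\item If $h$ is a $C^1$ conjugacy between the Siegel boundaries, then $Dh$ is complex linear along $\partial\cD_1$, and $\nu_2=\mu^k\nu_1$, where $k$ is the winding number of $\det Dh$ along $\partial\cD_1$.
\item If $h$ extends to a $C^1$ diffeomorphism between neighborhoods of $\overline{\cD_1}$ and $\overline{\cD_2}$ in $\C^2$ that maps $\cD_1$ onto $\cD_2$, then $\nu_1=\nu_2$.
\end{enumerate}
\end{thmB}

By Theorem \ref{GRY}, the hypothesis holds when $\mu=\mu_*$ and $|\nu_1|<\epsilon$. Thus distinct maps in Yang's family are never conjugate on their closed Siegel disks by such a diffeomorphism, even if their Jacobians have the same modulus. We also extend the result of \cite{YaY}.

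\begin{cor}\label{nonsmooth}
Let $\theta\in\cH$ and $0<|\nu|<1$. Then $\partial\cD$ is not contained in a $C^1$-smooth real curve or in a smooth complex curve. If it is a Jordan curve, then no arc of it lies in a $C^1$ real hypersurface of $\C^2$.
\end{cor}

Everything is deduced from the following statement.

\begin{thm}\label{obstruction}
Let $\theta\in\cH$ and $0<|\nu|<1$. If $\partial\cD$ has a dominated splitting, then two distinct points of $\partial\cD$ lie on the same strong stable manifold.
\end{thm}

This is a counterpart of the theorem of Ghys \cite{Gh} and Herman \cite{He} that a rational map of degree at least two is not injective near the boundary of a Siegel disk with rotation number in $\cH$. Failure of domination is the usual substitute for a critical point (see \cite{Va}). Lyubich and Peters \cite{LP} excluded rotation domains when the \emph{entire} Julia set is dominated and, in degree two, $|b|<1/4$. Our reduction to one variable follows the method of Lyubich, Radu and Tanase \cite{LRT}, who treat a neighborhood of a semi-neutral fixed point.

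Three things are not achieved here. We do not remove the Jordan hypothesis from the Multiplier Theorem. We do not decide whether $k\ne0$ occurs in the H\'enon family, although Section \ref{sec:motivation} shows that it occurs for general holomorphic maps. Finally, we give no analogue of the bound on the H\"older exponent that accompanies Theorem \ref{Yang} in \cite{Y1}.

The contrast with one variable is complete: there, McMullen \cite{Mc} proved that bounded type Siegel boundaries of quadratic-like maps are $C^{1+\alpha}$ rigid.

\section{Motivation}\label{sec:motivation}

This section is informal and is not used in the proofs. In \cite{dCLM,Y1}, renormalization locates a point at which the invariant set is tangent to the strong stable direction. Near this point the set lies roughly on a parabola $(t^2,t)$, whose $n$th image looks like $(t^2,b^nt)$. Short chords at that point are thus contracted at the rate $|b|$, and a bi-Lipschitz conjugacy must respect this rate.

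We do not try to locate such a point. If no chords were contracted in this way, the closed Siegel disk would lie in a normally attracting real surface. On that surface, the map would be injective and, for a suitable complex structure, holomorphic. The condition $\theta\in\cH$ would then allow us to enlarge the Siegel disk, which is absurd.

Two examples explain the form of our results. First, some quadratic polynomials $f$ have Siegel disks with smooth boundaries \cite{ABC}. The maps $(f(z),\nu w)$ then have the same boundary dynamics for all $\nu$, so a local argument needs more arithmetic than linearizability. Second, blow up the fixed point of $H_{\mu,\nu}$. The strict transform of $\cD$ is a Siegel disk of the lifted map, with multipliers $\mu$ and $\nu/\mu$, while nothing has changed near $\partial\cD$. So even the holomorphic germ along the boundary determines $\nu$ at best up to a power of $\mu$.

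\section{Metric Exponents on the Siegel Boundary}\label{sec:exponents}

From now on $\theta\in\cH$. Write $H=H_{\mu,\nu}$, $\Lambda=\partial\cD$ and $\Gamma_r=\phi(\{|z|=r\})$.

The points with bounded two-sided orbit form a compact set, so $\phi$ is bounded. Since $\cD$ is closed in $\mathcal C$, the invariant set
\[
\Lambda=\bigcap_{r<1}\overline{\phi(\{r<|z|<1\})}
\]
is compact, connected and disjoint from $\mathcal C$. It contains the radial limits of $\phi$, so it is not a point. Every neighborhood of $\Lambda$ contains $\Gamma_r$ for all $r$ close to $1$.

The function $\det D\Phi$ is invariant under $(z,w)\mapsto(\mu z,\nu w)$, hence constant. We normalize it to be $1$. With $e(z):=\partial_w\Phi(z,0)$ we have
\begin{equation}\label{frame}
DH(\phi(z))\,\phi'(z)=\mu\,\phi'(\mu z),\qquad DH(\phi(z))\,e(z)=\nu\, e(\mu z),
\end{equation}
and $\det(\phi',e)=1$. Note also that $\phi$ does not extend to a holomorphic embedding of a larger disk. Indeed, $H$ would rotate the larger disk and contract its normal bundle at the rate $|\nu|$. That disk would attract a neighborhood of itself, so it would lie in $\mathcal C$, although it meets $\Lambda$.

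\begin{lem}\label{no trap}
Let $V\subset\Lambda$ be non-empty and relatively open. If $H^n(\overline V)\subset V$ for some $n\neq0$, then $V=\Lambda$.
\end{lem}

\begin{proof}
Put $F=H^n$ and $Y=F(\overline V)$, and suppose that $V\ne\Lambda$. Since $\Lambda$ is connected, $Y\neq V$. Take $x\in V\setminus Y$, and $\delta>0$ such that $x$ and $\Lambda\setminus V$ are at distance more than $2\delta$ from $Y$. Write $N_\eta$ for the $\eta$-neighborhood in $\C^2$. Choose $\eta<\delta$ with $F(N_\eta(\overline V))\subset N_\delta(Y)$. Then choose $r$ such that $\Gamma_r\subset N_\eta(\Lambda)$ and $\Gamma_r$ contains a point $y$ with $|y-x|<\eta$.

A point of $\Gamma_r\cap N_\delta(Y)$ is within $\eta$ of a point of $\Lambda$, and the latter must belong to $V$. By induction, $F^k(y)\in N_\delta(Y)$ for all $k\geq1$. But $\operatorname{dist}(y,Y)>\delta$, and $y$ is recurrent because $F$ rotates $\Gamma_r$. This is a contradiction.
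\end{proof}

Let $\cP$ be the set of pairs $(p,v)$ such that
\[
v=\lim\frac{y_k-x_k}{|y_k-x_k|}\quad\text{for some } x_k\neq y_k \text{ in }\Lambda\text{ with }x_k,y_k\to p.
\]
It is compact, its fibers $\cP_p$ are non-empty, and it is invariant under the action of $DH$ on unit vectors. For $n\in\Z$ let
\[
\ell_n(p):=\limsup_{\substack{x,y\to p\\ x\neq y\in\Lambda}}\frac{|H^n(x)-H^n(y)|}{|x-y|}=\max_{v\in\cP_p}|DH^n(p)v| .
\]
These functions are upper semicontinuous and submultiplicative. Let $m$ be an ergodic invariant probability measure on $\Lambda$. By Kingman's theorem, the \emph{metric exponents}
\[
\lambda^+(m):=\lim_{n\to\infty}\frac1n\log\ell_n(p),\qquad \lambda^-(m):=-\lim_{n\to\infty}\frac1n\log\ell_{-n}(p)
\]
exist and are constant $m$-almost everywhere. The first expression for $\ell_n$ shows that they are preserved by bi-Lipschitz conjugacies.

\begin{lem}\label{signs}
For every ergodic $m$ we have $\lambda^-(m)\leq0\leq\lambda^+(m)$.
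\end{lem}

\begin{proof}
Suppose that $\lambda^+(m)<0$. Then $\int\log\ell_N\,dm<0$ for some $N\geq1$. By semicontinuity there is a continuous function $g>\log\ell_N$ with $\int g\,dm<0$. By compactness there is $\delta>0$ such that
\[
|H^N(x)-H^N(y)|\leq e^{g(x)}|x-y|\qquad\text{for } x,y\in\Lambda,\ |x-y|\leq\delta .
\]
Choose an $H^N$-recurrent point $p$ for which $S_k:=\sum_{j<k}g(H^{Nj}(p))$ tends to $-\infty$. Let $\rho>0$ be so small that $\rho e^{S_k}\leq\delta$ for all $k\geq0$ and $V:=\Lambda\cap B(p,\rho)\neq\Lambda$. By induction, $H^{Nk}(\overline V)$ lies within $\rho e^{S_k}$ of $H^{Nk}(p)$. At a late and close return of $p$ we get $H^{Nk}(\overline V)\subset V$, contrary to Lemma \ref{no trap}. The same argument for $H^{-1}$ gives $\lambda^-(m)\leq0$.
\end{proof}

To study $C^1$ conjugacies we use the tangent spaces of $\Lambda$ in the sense of Whitney and Glaeser:
\[
\tau_p:=\bigcap\,\{\ker Dg(p) : g\in C^1(\C^2,\R),\ g|_\Lambda=0\}.
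\]
These real subspaces contain $\cP_p$, have closed graph, and are $DH$-invariant. The restriction to $\tau_p$ of the derivative of a $C^1$ map depends only on the values of the map on $\Lambda$. Hence a $C^1$ conjugacy $h$ induces isomorphisms $Dh(p)$ between the tangent spaces of $\Lambda_1$ and $\Lambda_2$, with
\begin{equation}\label{intertwine}
Dh(H_1(p))\,DH_1(p)=DH_2(h(p))\,Dh(p)\qquad\text{on }\tau_p .
\end{equation}

Let $\chi^-(m)\leq\chi^+(m)$ be the ordinary Lyapunov exponents, whose sum is $\log|\nu|$. We call $m$ \emph{spanning} if $\lambda^-(m)<0$.

\begin{prop}\label{dichotomy}
For every ergodic $m$ we have $\lambda^+(m)=\chi^+(m)\geq0$. If $m$ is not spanning, then $\lambda^+(m)=\lambda^-(m)=0$. If $m$ is spanning, then
\[
\lambda^+(m)+\lambda^-(m)=\log|\nu|,
\]
and for almost every $p$ the space $\tau_p$ meets both complex Oseledets lines $E^\pm_p$ non-trivially.
\end{prop}

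\begin{proof}
For fixed $p$, the number $\ell_n(p)$ is comparable to $\max|DH^n(p)v|$ over a finite subset of $\cP_p$ with the same span. By Oseledets' theorem, each of $\lambda^\pm$ is therefore equal to $\chi^+$ or $\chi^-$. Since $\chi^-<0$, Lemma \ref{signs} gives $\lambda^+=\chi^+\geq0$, and either $\lambda^-=\chi^+=0$ or $\lambda^-=\chi^-$.

Oseledets' theorem for the invariant measurable subbundle $\tau$ gives $\tau_p=(\tau_p\cap E_p^+)\oplus(\tau_p\cap E_p^-)$. When $\lambda^\pm=\chi^\pm$, the set $\cP_p$ lies in neither line, so both summands are non-zero.
\end{proof}

\section{Siegel Disks of Injective Maps}\label{sec:injective}

We need the theorem of Ghys and Herman on an arbitrary Riemann surface. The closure of the disk may then have many complementary components, and it need not have a planar neighborhood. We reduce this case to the following result.

\begin{thm}[P\'erez-Marco \cite{PM}; cf. \cite{He}]\label{PM}
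Let $K\subset\C$ be a compact connected set with connected complement, such that $\{0\}\subsetneq K$. Let $G$ be univalent near $K$, with $G(K)=K$, $G(0)=0$ and $G'(0)=e^{2\pi i\theta}$. Conjugating $G$ by the Riemann map of $\widehat\C\setminus K$ and reflecting, one obtains an analytic circle diffeomorphism with rotation number $\theta$.
\end{thm}

\begin{prop}\label{surface}
Let $U$ be a Riemann surface, and let $\phi:\D\to U$ be a conformal embedding whose image $\Delta$ has compact closure $X$. Let $f$ be an injective holomorphic map from a neighborhood of $X$ into $U$, with $f(\phi(z))=\phi(\mu z)$. If $\theta\in\cH$, then $\phi$ extends to a conformal embedding of a larger disk, on which the same equation holds.
\end{prop}

\begin{proof}
The count in Step 3 is in the spirit of prime end theory for surface homeomorphisms (see \cite{KLN}).

\emph{Step 1: a global model.} A neighborhood of $X$ embeds conformally in a closed Riemann surface, for instance in the double of a bordered neighborhood. Choose such a closed surface $\Sigma$ of least genus. Call the components of $\Sigma\setminus X$ \emph{lakes}.

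Every lake $W$ is simply connected. Otherwise it contains a simple closed curve that bounds no disk in $W$. Cutting along this curve, capping with disks and keeping the component of $X$ would lower the genus. As $W$ omits $\Delta$, there is a conformal isomorphism $\psi_W:\D\to W$.

Only finitely many lakes are not contained in the domain of $f$. Each of the others is mapped by $f$ onto a lake. For an exceptional lake $W$, take a thin collar $A=\psi_W(\{r<|z|<1\})$, with inner boundary curve $\gamma$. Then $f(A)$ lies in a lake $W'$ and is the component of $W'\setminus f(\gamma)$ that is not relatively compact in $W'$. So $f|_A$ extends to a diffeomorphism $W\to W'$.

We obtain a local diffeomorphism $F:\Sigma\to\Sigma$ that equals $f$ near $X$. It is a diffeomorphism, since $\phi(0)$ has only one preimage. It permutes the lakes, and it is holomorphic outside a compact subset $Z$ of finitely many lakes.

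For $n\geq1$, the map $F^n$ is holomorphic on a connected neighborhood of $X$ and is not the identity on $\Delta$. So it has only finitely many fixed points near $X$, each of positive index.

\emph{Step 2: periodic lakes.} Suppose that $F^n(W)=W$. By Schwarz reflection, $g:=\psi_W^{-1}\circ F^n\circ\psi_W$ extends analytically across $\T=\partial\D$, and $g|_\T$ is a diffeomorphism other than the identity. We claim that it has no fixed point.

Suppose that $g(\zeta)=\zeta\in\T$. Then $g'(\zeta)>0$. After replacing $F$ by $F^{-1}$ if necessary, the theorems of Koenigs and Leau--Fatou give a domain $\Omega\subset\D$ such that $g$ is holomorphic on $\Omega$, $g(\Omega)\subset\Omega$, and $g^k\to\zeta$ on $\Omega$. Take a path $\gamma:[0,\infty)\to\Omega$ with $\gamma(t+1)=g(\gamma(t))$.

The maps $\psi_W\circ g^k|_\Omega$ omit $\Delta$, so they form a normal family. Their limits take values in $\partial W$, so they are constant. Hence the diameters of the arcs $\psi_W(\gamma[k,k+1])$ tend to $0$. The accumulation set of $\psi_W\circ\gamma$ is thus a connected set of fixed points of $F^n$ in $\partial W\subset\partial\Delta$, that is, a single point $x$.

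By the Snail Lemma \cite[Lemma 16.2]{Mi}, $x$ is attracting or parabolic. Every point near $x$ therefore converges to $x$ under iteration of $F^n$ or of $F^{-n}$. This is impossible for points of $\Delta$, whose orbits are relatively compact in $\Delta$. The claim follows. Consequently, the fixed points of $F^n$ in $W$ form a compact set of total index $1$.

\emph{Step 3: counting fixed points.} Let $A_*$ be the action of $F$ on the first homology of $\Sigma$. Counting $\phi(0)$ and the periodic lakes in the Lefschetz formula, we get
\begin{equation}\label{Lefschetz}
2-\operatorname{tr}A_*^n\ \geq\ 1+\#\{W: F^n(W)=W\}\qquad (n\geq1).
\end{equation}
Suppose that $\Sigma$ has genus $d\geq1$. The eigenvalues $a_1,\dots,a_{2d}$ of $A_*$ have product $1$. For a suitable $n$, all the $a_j^n$ have argument in $(-\pi/3,\pi/3)$. Then $\operatorname{tr}A_*^n>\frac12\sum|a_j|^n\geq d\geq1$, contrary to \eqref{Lefschetz}. So $\Sigma$ is a sphere, and by \eqref{Lefschetz} there is at most one periodic lake.

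\emph{Step 4: surgery.} In each orbit of non-periodic lakes, give one lake its original complex structure, and transport this structure to the other lakes by the iterates of $F$. Keep the original structure elsewhere. Such an orbit meets $Z$ a bounded number of times, so the new structure has bounded dilatation. Let $\xi:\Sigma\to\widehat\C$ straighten it, with $\xi(\phi(0))=0$. The homeomorphism $G:=\xi\circ F\circ\xi^{-1}$ is holomorphic except on a compact subset of the image of the periodic lake, and $G'(0)=\mu$.

If there were no periodic lake, $G$ would be an elliptic M\"obius map and $\xi(\Delta)$ a round disk. Its exterior would give an invariant lake. So there is exactly one periodic lake $W_0$. It is fixed, and we may assume that $\infty\in\xi(W_0)$.

Apply Theorem \ref{PM} to $K=\xi(\Sigma\setminus W_0)$. Since $\theta\in\cH$, the circle map is analytically linearizable. Hence $K$ is surrounded by $G$-invariant Jordan curves arbitrarily close to it. Such a curve bounds a domain $\Delta'\supset K$ of which $G$ is a conformal automorphism, and a Riemann map of $\Delta'$ conjugates $G$ to a rotation. In this coordinate, the invariant simply connected domain $\xi(\Delta)\Subset\Delta'$ is a concentric disk.

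It follows that $X$ is a closed Jordan domain. So $W_0$ is the only lake, and $\xi$ is conformal. The Riemann map of $\Delta'$, suitably rescaled and composed with $\xi^{-1}$, is the required extension of $\phi$.
\end{proof}

\section{The Failure of Domination}\label{sec:domination}

A compact invariant set $X\subset\C^2$ is \emph{dominated} if it carries continuous invariant fields of complex lines $E^s$ and $E^c$ with
\[
\|DH^n|_{E^s}\|\leq C\kappa^n\|DH^n|_{E^c}\|\qquad(n\geq0)
\]
for some $\kappa<1$. Since $|b|<1$, the bundle $E^s$ is then uniformly contracted. Each $p\in X$ has a strong stable manifold $W^{ss}(p)$ tangent to $E^s_p$. Domination passes to compact invariant sets in a small neighborhood of $X$.

By \cite{BG}, domination is equivalent to the uniform exponential decay of the ratio of the two singular values of $DH^n$. That ratio is $|b|^n/\|DH^n\|^2$. Thus $X$ is dominated if and only if, for some $c>0$ and $\beta>|b|^{1/2}$,
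\begin{equation}\label{criterion}
\|DH^n(p)\|\geq c\beta^n\qquad\text{for all }p\in X,\ n\geq0 .
\end{equation}

We use the following case of the main theorem of \cite{BC}, applied to $H^{-1}$.

\begin{thm}[Bonatti, Crovisier]\label{BC}
Suppose that $X$ is dominated and that $W^{ss}(p)\cap X=\{p\}$ for all $p\in X$. Then $X$ lies in the interior of a $C^1$ real surface $S\subset\C^2$ that is tangent to $E^c$ along $X$, and $H$ maps a neighborhood of $X$ in $S$ into $S$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Suppose that $\Lambda$ is dominated, and that no strong stable manifold contains two of its points. Put $X=\overline{\cD}$.

For $r$ close to $1$, the set $\Lambda\cup\phi(\{r\leq|z|<1\})$ is dominated, so it satisfies \eqref{criterion}. By \eqref{frame}, so does $\phi(\{|z|\leq r\})$. Hence $X$ is dominated. A point of $\cD$ is not forward asymptotic to any other point of $X$, because $H$ rotates each $\Gamma_r$, and $\Gamma_r$ is at positive distance from $\Lambda$ and from each of the other circles. So Theorem \ref{BC} provides a surface $S\supset X$. By invariance of domain, $\cD$ is open in $S$.

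Next, as in \cite{LRT}, we make $H$ holomorphic on a neighborhood of $X$ in $S$. Extend $E^c$ and $E^s$ continuously to a neighborhood of $X$. Choose continuous norms on them for which domination holds with $C=1$. In unit frames,
\[
DH=\begin{bmatrix}a&\varepsilon_1\\ \varepsilon_2&d\end{bmatrix},
\]
where $|a|$ is bounded away from $0$, while $|d/a|\leq\kappa<1$ and $\varepsilon_1=\varepsilon_2=0$ on $X$. A vector $(u,su)$ of slope $s$ is sent to a vector with first component $(a+\varepsilon_1s)u$ and slope $(\varepsilon_2+ds)/(a+\varepsilon_1s)$.

Let $U$ be a small connected open neighborhood of $X$ in $S$, oriented by projection to $E^c$. Over $U$, all vectors tangent to $S$ have slope in $\overline\D$, and the slope map sends $\overline\D$ into itself, contracting it by a factor $\kappa'<1$. Along an orbit segment in $U$, the slopes of two tangent vectors therefore differ by at most $2\kappa'^j$ after $j$ steps. Their growth factors agree up to the convergent product $\prod_j(1+O(\kappa'^j))$. This has two consequences.
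\begin{enumerate}[label=(\alph*)]
\item The maps $DH^n(x)|_{T_xS}$ have uniformly bounded dilatation, over all orbit segments $x,\dots,H^n(x)$ in $U$.
\item If the backward orbit of $x$ stays in $U$, then $T_xS$ is a complex line.
\end{enumerate}

For $x\in U$, pull back the Euclidean conformal structure of $T_{H^n(x)}S$ to $T_xS$, for each $n\in\Z$ such that the orbit from $x$ to $H^n(x)$ stays in $U$. By (a), these structures form a uniformly bounded subset of the hyperbolic plane of conformal structures on $T_xS$. Following Sullivan and Tukia (see \cite{Tu}), let $\sigma(x)$ be the center of the smallest closed disk containing this subset. Then $\sigma$ is measurable, has bounded dilatation, and is preserved by $H$ on $U\cap H^{-1}(U)$. By (b), it is the Euclidean structure at every point whose full orbit stays in $U$.

By the measurable Riemann mapping theorem, $(U,\sigma)$ is a Riemann surface on which $H$ is holomorphic and injective near $X$, and $\phi:\D\to U$ is conformal. Proposition \ref{surface} extends $\phi$ to a larger disk, whose image is an invariant open subset of $U$. By (b), this image is a $C^1$ surface with complex tangent planes, hence a complex curve, and $\sigma$ is its induced complex structure. So the extension is a holomorphic embedding into $\C^2$. We saw in Section \ref{sec:exponents} that no such extension exists.
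\end{proof}

\begin{prop}\label{spanning}
There is a spanning ergodic measure on $\Lambda$.
\end{prop}

\begin{proof}
Suppose not. By Proposition \ref{dichotomy}, $\lambda^\pm(m)=0$ for all ergodic $m$. Consider the continuous function $\log|DH(p)v|$ on $\cP$. An ergodic measure on $\cP$ projects to an ergodic measure $m$ on $\Lambda$, and by Birkhoff's theorem it gives this function a mean between $\lambda^-(m)$ and $\lambda^+(m)$. So the mean vanishes for every invariant measure on $\cP$. Therefore
\begin{equation}\label{uniform}
\frac1n\log|DH^n(p)v|\to0\qquad\text{uniformly on }\cP .
\end{equation}
By \eqref{criterion}, $\Lambda$ is dominated. By Theorem \ref{obstruction}, there are distinct $x,y\in\Lambda$ with $y\in W^{ss}(x)$. The chords from $H^n(x)$ to $H^n(y)$ shrink and become tangent to $E^s$. They accumulate on some $(p,v)\in\cP$ with $v\in E^s_p$. This vector is contracted exponentially, contrary to \eqref{uniform}.
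\end{proof}

\section{Jordan Boundaries}\label{sec:jordan}

In this section all Siegel boundaries are assumed to be Jordan curves.

\begin{lem}\label{extension}
The map $\phi$ extends to a homeomorphism $\overline\D\to\overline{\cD}$.
\end{lem}

\begin{proof}
The radial limit $\phi^*:\T\to\Lambda$ exists almost everywhere, is equivariant, and takes each value on a null set. So the circle homeomorphism $H|_\Lambda$ has a non-atomic ergodic measure, and hence no periodic point. Let $\pi:\Lambda\to\T$ be its monotone semiconjugacy to an irrational rotation. Then $\pi\circ\phi^*$ is an eigenfunction of the rotation by $\mu$, so it equals $cz^k$ with $k\neq0$.

Thus $\phi^*$ agrees almost everywhere with $\pi^{-1}(cz^k)$, which has one-sided limits at every point. By Lindel\"of's theorem, the boundary values of a bounded holomorphic function have no jumps. So $\phi^*$ agrees almost everywhere with a continuous map, and $\phi$ extends continuously.

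If $\phi(z)=\phi(w)$ with $z,w\in\T$, then $\phi(\zeta z)=\phi(\zeta w)$ for all $\zeta\in\T$, by equivariance and continuity. By the maximum principle this holds for all $\zeta\in\D$, and so $z=w$.
\end{proof}

In particular, $H|_\Lambda$ is minimal and uniquely ergodic, and it has no asymptotic pairs of points. Write $A(z):=DH(\phi(z))$ for $z\in\overline\D$.

\begin{lem}\label{no line}
The set $\Lambda$ is not dominated, and it carries no continuous invariant field of complex lines.
\end{lem}

\begin{proof}
The first assertion follows from Theorem \ref{obstruction}. If $E$ were such a field, then by unique ergodicity $\frac1n\log\|DH^n|_E\|$ would converge uniformly to $\chi^+$ or to $\chi^-$. We have
\[
\|DH^n\|\geq\max\bigl\{\|DH^n|_E\|,\ |b|^n/\|DH^n|_E\|\bigr\}.
\]
In either case the right side has exponential rate $\chi^+\geq0$, and \eqref{criterion} would hold.
\end{proof}

The next statement rules out conjugacies that reverse the complex structure. Subscripts refer to two maps $H_j=H_{\mu,\nu_j}$, which may coincide.

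\begin{prop}\label{antilinear}
Let $N(z)$, $z\in\T$, be a continuous family of anti-linear maps of $\C^2$ with $N(\mu z)A_1(z)=A_2(z)N(z)$. Then $N\equiv0$.
\end{prop}

\begin{proof}
The rank of $N$ is invariant and semicontinuous, hence constant. It is not $1$, since $\ker N$ would contradict Lemma \ref{no line}. Suppose that it is $2$, and write $N(z)v=B(z)\bar v$ with $B:\T\to GL_2(\C)$ continuous. Below, $\phi$, $e$, $b$ and $H$ refer to $H_1$.

Fix $2\leq s<\infty$, and let $\mathbf H_s$ be the Hardy space of $\C^2$-valued functions with exponent $s$. We first show that $\phi',e\in\mathbf H_s$. For $k\geq0$ put
\[
V_k:=\{f\in\mathbf H_s: z^kB\bar f\in\mathbf H_s\}.
\]
This is the kernel of the Toeplitz operator on $\mathbf H_s$ with symbol $z^{-k-1}\bar B$. By the Gohberg--Krein theorem (see \cite[Chapter 2]{BoSi}), a Toeplitz operator with a continuous invertible matrix symbol is Fredholm on $\mathbf H_s$, and its index is minus the winding number of the determinant of the symbol. Hence
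\begin{equation}\label{dimension}
2k-O(1)\leq\dim V_k<\infty .
\end{equation}

Define $\mathcal Lf(z):=A_1(\bar\mu z)f(\bar\mu z)$. If $f\in V_k$ and $g=z^kB\bar f$, then
\[
z^kB(z)\overline{\mathcal Lf(z)}=\mu^kA_2(\bar\mu z)\,g(\bar\mu z).
\]
Both $A_1$ and $A_2$ are bounded and holomorphic on $\D$, so $\mathcal L$ preserves $V_k$. By \eqref{frame},
\[
\mathcal L(f_1\phi'+f_2e)(z)=\mu f_1(\bar\mu z)\,\phi'(z)+\nu_1f_2(\bar\mu z)\,e(z).
\]
Thus $\mathcal L$ is diagonal on the Taylor coefficients of $f_1$ and $f_2$, with the pairwise distinct eigenvalues $\mu^{1-j}$ and $\nu_1\mu^{-j}$, $j\geq0$. The finite-dimensional invariant space $V_k$ is therefore spanned by vectors $z^ju$ with $u\in\{\phi',e\}$.

If $z^ju\in V_k$, then $u\in\mathbf H_s$ and $z^{k-j}B\bar u\in\mathbf H_s$. Fixing a non-zero Fourier coefficient of $B\bar u$, we see that $j\leq k+O(1)$. So each choice of $u$ contributes at most $k+O(1)$ dimensions. By \eqref{dimension}, both choices occur for large $k$. This proves that $\phi',e\in\mathbf H_s$.

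It follows that $|\phi'(z)|+|e(z)|\leq C_s(1-|z|)^{-1/s}$. Also $|\phi'|\geq1/|e|$, since $\det(\phi',e)=1$. For $z\in\T$ and $r<1$, \eqref{frame} and integration along the radius give
\[
\|DH^n(\phi(rz))\|\geq c_s(1-r)^{2/s},\qquad |\phi(z)-\phi(rz)|\leq C(1-r)^{1/2}.
\]
By the chain rule there is $L$ such that $\|DH^n(p)-DH^n(q)\|\leq L^n|p-q|$ for $p,q\in\overline{\cD}$ and $n\geq1$. Choose $\rho\in(0,1)$ with $L\rho^{1/2}<|b|$, and then $s$ with $\rho^{2/s}>|b|^{1/4}$. Taking $r=1-\rho^n$, we obtain
\[
\|DH^n(\phi(z))\|\geq c_s|b|^{n/4}-C|b|^n\qquad (z\in\T).
\]
So \eqref{criterion} holds on $\Lambda_1$, contrary to Lemma \ref{no line}.
\end{proof}

\begin{prop}\label{full tangent}
We have $\tau_p=\C^2$ for every $p\in\Lambda$.
\end{prop}

\begin{proof}
The fields $\tau$ and $\tau\cap i\tau$ are invariant and have closed graphs. By minimality their dimensions are constant, so they are continuous. By Lemma \ref{no line}, $\tau\cap i\tau$ is not a complex line, and $\tau$ is not a real line. So either $\tau=\C^2$, or $\C^2=\tau\oplus i\tau$. In the second case, the reflection $u+iv\mapsto u-iv$ with $u,v\in\tau$ is continuous, anti-linear, and commutes with $DH$. This contradicts Proposition \ref{antilinear} with $H_2=H_1$.
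\end{proof}

\section{Non-rigidity}\label{sec:nonrigidity}

We now prove the remaining statements of Section \ref{sec:introduction}. Write $b_j=\mu\nu_j$.

\begin{proof}[Proof of the Non-rigidity Theorem]
By Propositions \ref{dichotomy} and \ref{spanning},
\[
\log|\nu|=\min_m\,\bigl(\lambda^+(m)+\lambda^-(m)\bigr),
\]
where $m$ runs over the ergodic measures on $\Lambda$. The right side is a bi-Lipschitz invariant. This proves (i).

For (ii), fix a spanning measure $m$ for $H_1$. Choose measurable unit vectors $v^\pm(p)\in E_p^\pm$, and define $a^\pm$ by $DH_1(p)v^\pm(p)=a^\pm(p)v^\pm(H_1(p))$.

Let $h$ be a $C^1$ conjugacy to some $H_2$. The measure $h_*m$ is spanning, with the same exponents. By \eqref{intertwine}, $Dh$ maps the non-zero real space $\tau_p\cap E_p^\pm$ injectively into the corresponding Oseledets line $\tilde E^\pm_{h(p)}$ of $H_2$.

We construct from it a bijection $L_p^\pm:E^\pm_p\to\tilde E^\pm_{h(p)}$. If $\tau_p\cap E^\pm_p$ is a real line, extend $Dh$ complex linearly. Otherwise, take the complex linear part of $Dh|_{E_p^\pm}$ if it is non-zero, and the anti-linear part if it is zero. In each case $L^\pm$ intertwines $DH_1$ and $DH_2$. By ergodicity, the same case occurs almost everywhere.

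The measurable function $\delta:=\det(L^+v^+,L^-v^-)$ does not vanish, and
\[
b_2\,\delta=\alpha^+\alpha^-\cdot(\delta\circ H_1),\qquad \alpha^\pm\in\{a^\pm,\overline{a^\pm}\}.
\]
There are four possibilities for $(\alpha^+,\alpha^-)$, and they do not depend on $H_2$. If $(b_2,\delta)$ and $(b_2',\delta')$ solve the same equation, then $\delta/\delta'$ is a measurable eigenfunction of $(H_1,m)$ with eigenvalue $b_2/b_2'$. An ergodic system on a compact metric space has only countably many eigenvalues, and (ii) follows.
\end{proof}

\begin{proof}[Proof of the Multiplier Theorem]
Let $h$ be a $C^1$ conjugacy. Then $\Lambda_2$ is also a Jordan curve, and Section \ref{sec:jordan} applies to both maps. The circle homeomorphism $\phi_2^{-1}\circ h\circ\phi_1$ commutes with an irrational rotation, so it is a rotation. After reparameterizing $\phi_2$, we have $h\circ\phi_1=\phi_2$ on $\T$.

By Proposition \ref{full tangent}, \eqref{intertwine} holds on all of $\C^2$. Write $Dh(\phi_1(z))=M(z)+N(z)$, with $M$ complex linear and $N$ anti-linear. Each summand intertwines $A_1$ and $A_2$ on $\T$. By Proposition \ref{antilinear}, $N=0$ on $\T$. So $M$ is invertible there, and
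\[
b_1\det M(\mu z)=b_2\det M(z)\qquad(z\in\T).
\]
Comparing Fourier coefficients gives $\det M(z)=cz^k$ and $b_2=\mu^kb_1$ for some $k\in\Z$. This proves (i).

Under the hypothesis of (ii), $M$ and $N$ are continuous on $\overline\D$. For $p\in\cD_j$, let $U_j(p)\in SU(2)$ have first column $\phi_j'/|\phi_j'|$, evaluated at $\phi_j^{-1}(p)$. Since $h(\cD_1)=\cD_2$, the real linear map
\[
Q(z):=U_2(h(p))^{-1}\,Dh(p)\,U_1(p),\qquad p=\phi_1(z),\ z\in\D,
\]
preserves $\C\times\{0\}$. It is thus block triangular, and its diagonal blocks are real linear automorphisms of $\C$ with uniformly bounded inverses.

The anti-linear parts of these blocks tend to $0$ as $|z|\to1$. So the blocks preserve orientation near $\T$, and by continuity on all of $\D$. Hence their complex linear parts $q_1,q_2$ never vanish. The complex linear part of $Q$ is triangular, so $\det M=q_1q_2\neq0$ on $\D$. Thus $\det M$ has no zero on $\overline\D$, and its winding number $k$ along $\T$ is $0$.
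\end{proof}

\begin{proof}[Proof of Corollary \ref{nonsmooth}]
If a neighborhood of $p$ in $\Lambda$ lies in a $C^1$ submanifold, then $\tau_p$ lies in the tangent space of that submanifold. By Propositions \ref{dichotomy} and \ref{spanning}, some $\tau_p$ is not contained in any complex line. This gives the first assertion. The second follows from Proposition \ref{full tangent}.
\end{proof}

\end{document}
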